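\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\covol}{\operatorname{covol}}

\title[Squarefree numbers in progressions to large moduli]{Squarefree numbers in arithmetic progressions to moduli up to $X^{4/5}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an asymptotic formula, with a power saving, for the number of squarefree integers up to $X$ in a reduced class $a$ modulo $q$, for every modulus $q\le X^{4/5-\epsilon}$, prime or not, and every $|a|\le X^{1/5}$. The restriction on $a$ weakens as $q$ decreases, and it disappears if $q$ has a suitable smooth factor of size $q^{1/4}$. The proofs are unconditional and use a determinant method in place of exponential sums.
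\end{abstract}

\maketitle

\section{Introduction and statement of results}

\subsection{Squarefree numbers in arithmetic progressions}

The square $\mu^2$ of the M\"obius function is the indicator function of the squarefree integers. For $X\ge2$ and coprime integers $a$ and $q\ge1$, put
$$
E(X,q,a):=\sum_{\substack{n\le X\\ n\equiv a\ (\mathrm{mod}\ q)}}\mu^2(n)-\frac1{\varphi(q)}\sum_{\substack{n\le X\\ (n,q)=1}}\mu^2(n).
$$
Sharpening an estimate of Prachar \cite{Prachar}, Hooley \cite{Hooley} proved that
\begin{equation}\label{hooley}
E(X,q,a)\ll (X/q)^{1/2}+q^{1/2+\epsilon}.
\end{equation}
So for $q\le X^{2/3-\epsilon}$ there is $\delta=\delta(\epsilon)>0$ with
\begin{equation}\label{goal}
E(X,q,a)\ll_\epsilon \frac{X^{1-\delta}}{q}.
\end{equation}
The conjectured range is $q\le X^{1-\epsilon}$.

Nunes \cite{Nunes1} was the first to pass the exponent $2/3$. Using bilinear sums of exponential sums, he reached $13/19=0.684\ldots$ for prime $q$, saving any power of $\log X$. Building on work of Heath-Brown \cite{HBleast} and Pierce, he then proved \eqref{goal} with the exponent $25/36=0.694\ldots$ for squarefree $q$ \cite{Nunes2}. For squarefree moduli having only small prime factors, Mangerel \cite{Mangerel} obtained $196/261=0.750\ldots$.

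We reach the exponent $4/5$ in two situations. In the first, nothing is assumed about the modulus.

\begin{thm}\label{small}
For every $\epsilon>0$ there is $\delta>0$ such that \eqref{goal} holds uniformly for $X\ge2$ and coprime integers $a$, $q$ with
$$
1\le q\le X^{\frac45-\epsilon},\qquad |a|\le X^{\frac15}.
$$
\end{thm}

For example, if $q\to\infty$ and $H\ge q^{1/4+\epsilon}$, then the proportion of squarefree numbers among $q+1,2q+1,\dots,Hq+1$ is $\prod_{p\nmid q}(1-p^{-2})+o(1)$. In the second situation, nothing is assumed about the class.

\begin{thm}\label{smooth}
For every $\epsilon>0$ there is $\delta>0$ with the following property. Let $q=q_1q_2\le X^{4/5-\epsilon}$, where $(q_1,q_2)=1$, $q_1\ge q^{1/4}$, and no prime power dividing $q_1$ exceeds $X^\delta$. Then \eqref{goal} holds uniformly for all $a$ coprime to $q$.
\end{thm}

The factor $q_2$ is arbitrary, so it may be a prime of size $q^{3/4}$. Theorem \ref{small} is the case $\theta=4/5$ of the next statement, which trades the size of $q$ against that of $a$. Put
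$$
\theta_0:=\frac{3+\sqrt3}6,\qquad \alpha(\theta):=1-\theta+\sqrt{3\theta(4-5\theta)}.
$$

\begin{thm}\label{range}
For every $\epsilon>0$ there is $\delta>0$ such that \eqref{goal} holds uniformly for $\theta_0\le\theta\le4/5$, $X\ge2$ and coprime integers $a$, $q$ with
$$
1\le q\le X^{\theta-\epsilon},\qquad |a|\le X^{\alpha(\theta)}.
$$
For $\theta=\theta_0$ the condition on $|a|$ may be omitted.
\end{thm}

In particular, Theorem \ref{range} contains the ranges of \cite{Nunes1,Nunes2,Mangerel}. Our progressions may have as few as $X^{1/5+\epsilon}$ terms. This matches the length of the short intervals treated by Filaseta and Trifonov \cite{FT}, which Pandey \cite{Pandey} has since reduced slightly.

We do not reach the conjectured range, and for prime $q$ we do not reach $4/5$ in every class. Granville \cite{Granville} showed that the $abc$ conjecture settles the analogous problem for short intervals. Nothing below depends on that conjecture or on any proposed proof of it.

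\subsection{Counting solutions of a congruence}

As in the earlier work, the difficulty lies in the terms of the progression that have a large square factor. From now until the end of Section \ref{bounds} we assume that $(a,q)=1$ and
\begin{equation}\label{standing}
X^{1/2}\le q\le X,\qquad H:=X/q,\qquad H^{1/2}\le N\le X^{1/2},\qquad M:=X/N^2,
\end{equation}
and we study the set
$$
\cS=\cS(N):=\{(m,n)\in\Z_{>0}^2:\ N<n\le2N,\ mn^2\le X,\ mn^2\equiv a\ (\mathrm{mod}\ q)\}.
$$
The divisor bound gives $\#\cS\ll X^\epsilon H$, and we need to save a power of $X$ over this.

\begin{thm}\label{count1}
Let $\epsilon>0$, and let $b\ge0$ and $2\le d\le4$ be real numbers with
\begin{equation}\label{bd}
3b^2+3bd+d^2=6b+4d.
\end{equation}
Put $Y=H^{1/2}q^{1/(3b+2d)}$. If $|a|\le X^{1-\epsilon}Y^{-d}$, or if $d=2$, then
$$
\#\cS\ll_\epsilon X^\epsilon Y.
$$
\end{thm}

The main case is $(b,d)=(0,4)$, where $Y=X^{1/2}q^{-3/8}$. A factorization of $q$ gives the same bound.

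\begin{thm}\label{count2}
Let $\epsilon>0$ and let $q=q_1q_2\le X^{4/5}$, where $(q_1,q_2)=1$, $q_1\ge q^{1/4}$, and no prime power dividing $q_1$ exceeds $X^{\epsilon/10}$. Then
$$
\#\cS\ll_\epsilon X^{1/2+\epsilon}q^{-3/8}.
$$
\end{thm}

We use the determinant method of Bombieri and Pila \cite{BP} and Heath-Brown \cite{HBdensity}, which was applied to other problems on squarefree numbers in \cite{HBn2} and \cite{Reuss}. The range of $n$ is cut into about $Y$ cells, and the solutions in each cell are shown to lie on a curve. The congruence is exploited through the powers of the integer $h=(mn^2-a)/q$. This device is due to Coppersmith \cite{Coppersmith}, and it was used to find square factors in \cite{BDH}.

Two further points are needed. First, a determinant gains more when two approximations hold for the same absolute value. If $a$ is small, then $m/h$ is very close to $q/n^2$ in $\R$, and we take the cells to be intervals. If $r\mid q$, then $m$ is determined by $n$ modulo $r$, and we use classes modulo $r$. Secondly, we can afford only $X^\epsilon$ points per curve on average. To get this we follow each curve through larger and larger cells until its equation ceases to be small, and count its points there. That a large equation helps in such a count is a principle found in \cite{EV} and \cite{Walsh}.

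\section*{Structure of the article}

Section \ref{algebraic} proves a Gauss lemma for the ring in which our auxiliary polynomials lie, and collects standard facts on plane curves. Section \ref{bounds} reduces the estimation of $\#\cS$ to that of a determinant, and then proves Theorems \ref{count1} and \ref{count2}. Theorems \ref{small}, \ref{smooth} and \ref{range} are deduced in Section \ref{final}.

\section{Algebraic considerations}\label{algebraic}

We use $m$ and $n$ both for indeterminates and for their values. \emph{Irreducible} means irreducible in $\Q[m,n]$. Implied constants may depend on $\epsilon$, on $\delta$ and on a bound $D$ for the degrees. We use B\'ezout's theorem in the form that two coprime polynomials of degree at most $D$ have at most $D^2$ common zeros.

Let $r$ be a unitary divisor of $q$, that is, $q=rq'$ with $(r,q')=1$. Let $m_0,n_0$ be integers with $m_0n_0^2\equiv a\pmod r$. Inside $\Q[m,n]$ put
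\begin{equation}\label{ring}
x=\frac{n-n_0}r,\qquad y=\frac{m-m_0}r,\qquad h=\frac{mn^2-a}q,\qquad \cR=\Z[x,y,h].
\end{equation}
If $(m,n)\in\cS$ and $n\equiv n_0\pmod r$, then $m\equiv m_0\pmod r$. Hence every element of $\cR$ takes an integer value at such a point. We call $f\in\cR$ \emph{primitive} if $f\notin p\cR$ for every prime $p$.

\begin{lem}\label{gauss}
The ring $\cR$ has the following properties.
\begin{enumerate}[(i)]
\item Every non-zero polynomial in $\Q[m,n]$ has a rational multiple that is primitive.
\item If $f$ is primitive, $G\in\Q[m,n]$ and $fG\in\cR$, then $G\in\cR$.
\item If $f\in\cR$, written in terms of $m$ and $n$, has no monomial divisible by $mn^2$, then $f\in\Z[x,y]$.
\end{enumerate}
\end{lem}

\begin{proof}
The polynomial $g=(mn^2-a)/r$ lies in $\Z[x,y]$, and its coefficient of $x^2y$ is $r^2$. So $q'T-g$ has content $1$, and
$$
\cR\simeq\Z[x,y,T]/(q'T-g).
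$$
If $p\nmid q'$, then $\cR/p\cR\simeq\F_p[x,y]$. If $p\mid q'$, then $p\nmid ar$ and
$$
\cR/p\cR\simeq\F_p[m,n,T]/(mn^2-a).
$$
Both rings are integral domains, so every rational prime is a prime element of $\cR$.

Since $\cR$ is a Noetherian domain, a non-zero element cannot be divided by primes indefinitely. This gives (i).

For (ii), let $c\ge1$ be the least integer with $cG\in\cR$. A prime $p\mid c$ would divide $f\cdot cG$ in $\cR$, hence would divide $cG$, contrary to the minimality of $c$.

For (iii), let $c\ge1$ be the least integer with $cf\in\Z[x,y]$, and suppose that $p\mid c$. Then $cf$ is non-zero in $\F_p[x,y]$ but zero in $\cR/p\cR$. So $p\mid q'$, and the reduction of $cf$ is a non-zero multiple of $mn^2-a$ in $\F_p[m,n]$. Its monomials of highest degree are divisible by $mn^2$, a contradiction.
\end{proof}

\begin{lem}\label{curves}
Let $f$ be irreducible of degree at most $D$, and let $\mathcal Z$ be the set of its zeros in $\cS$.
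\begin{enumerate}[(i)]
\item If $\#\mathcal Z>D^2$, then $f$ is proportional to a polynomial in $\Z[m,n]$ whose coefficients are at most $X^{O(1)}$ in absolute value.
\item If $f$ has a monomial divisible by $mn^2$, then $\#\mathcal Z\ll X^{1/8+\epsilon}$.
\item If $f$ has such a monomial and has degree $1$ in $m$, then $\#\mathcal Z\ll X^\epsilon$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) By B\'ezout's theorem, the polynomials of degree at most $\deg f$ that vanish at $D^2+1$ given points of $\mathcal Z$ are the scalar multiples of $f$. Apply Cramer's rule to this linear system.

(ii) If $f$ is not absolutely irreducible, each rational zero lies on two conjugate components, so $\#\mathcal Z\ll1$. Otherwise we use Heath-Brown's form \cite[Theorem 15]{HBcounting} of the Bombieri--Pila bound. For $B_1,B_2\ge2$, an absolutely irreducible polynomial of degree at most $D$ has
$$
\ll T^\epsilon\exp\Big(\frac{\log B_1\log B_2}{\log T}\Big)
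$$
integer zeros with $|m|\le B_1$ and $|n|\le B_2$, where $T$ is the maximum of $B_1^iB_2^j$ over the monomials $m^in^j$ that occur in it. Take $B_1=2M$ and $B_2=2N$. Then $8X=B_1B_2^2\le T\le X^{O(1)}$ and $\log B_1\log B_2\le\frac18(\log 8X)^2$, which gives the claim.

(iii) By (i) we may assume that $f=f_1(n)m+f_0(n)$ has integer coefficients of size at most $X^{O(1)}$. The polynomials $f_0$ and $f_1$ are coprime, and $\deg f_1\ge2$. At a point of $\mathcal Z$ the integer $f_1(n)$ divides $f_0(n)$, so it divides the non-zero resultant of $f_0$ and $f_1$. This leaves $O(X^\epsilon)$ values of $n$, each of which determines $m$.
\end{proof}

The last lemma is the basic divisibility property of \cite{HBdensity}.

\begin{lem}\label{local}
Let $\ell$ be a prime and $f\in\Z[m,n]$. Let $P_1,\dots,P_s\in\Z^2$ be zeros of $f$, all congruent modulo $\ell$, with $\ell\nmid\frac{\partial f}{\partial m}(P_1)$. For any $G_1,\dots,G_s\in\Z_\ell[m,n]$, the determinant $\det(G_i(P_j))$ is divisible by $\ell^{s(s-1)/2}$.
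\end{lem}

\begin{proof}
Write $P_j=(m_j,n_1+T_j)$, so that $\ell\mid T_j$. By Hensel's lemma there is $\phi\in\Z_\ell[[T]]$ with $m_j=\phi(T_j)$ for all $j$. Thus $G_i(P_j)=\sum_kg_{ik}T_j^k$ with $g_{ik}\in\Z_\ell$. When the determinant is expanded by multilinearity, each non-zero term involves $s$ distinct exponents $k$, and their sum is at least $s(s-1)/2$.
\end{proof}

\section{Bounds for the number of solutions}\label{bounds}

Fix $\delta>0$. Throughout this section we may assume that $X$ is large.

A \emph{chain} is a sequence of pairs $(r_\nu,L_\nu)$, $0\le\nu\le t$, starting with $(1,1)$, in which each $r_\nu$ is a unitary divisor of $q$, each $L_\nu$ is a power of $2$, and
$$
r_\nu\mid r_{\nu+1},\qquad L_\nu\mid L_{\nu+1},\qquad 2\le Y_{\nu+1}/Y_\nu\le X^\delta,\qquad\text{where } Y_\nu:=r_\nu L_\nu.
$$
Cut $(N,2N]$ into $L_\nu$ half-open intervals of equal length. A \emph{cell} $c$ of level $\nu$ consists of one of these intervals $I$ and a reduced class $n_0$ modulo $r_\nu$. There are at most $Y_\nu$ cells of level $\nu$. For $\nu\ge1$, each of them refines a unique cell of level $\nu-1$, its \emph{parent}.

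To a cell $c$ we attach the ring $\cR_c$ given by \eqref{ring} with $r=r_\nu$, the rectangle $\cB_c=[0,M]\times\overline I$, and the set
$$
\cS_c=\{(m,n)\in\cS:\ n\in I,\ n\equiv n_0\ (\mathrm{mod}\ r_\nu)\}\subset\cB_c.
$$
In the coordinates $x$ and $y$, the sides of $\cB_c$ have lengths $N/Y_\nu$ and $M/r_\nu$.

\subsection{Reduction to a determinant}

\begin{prop}\label{main}
Let $K,R\ge1$ be integers and let
\begin{equation}\label{omega}
0<\omega\le\frac{R^2}{K+2}-\frac R2.
\end{equation}
Fix a chain. Suppose that for every $\nu$ and every cell $c$ of level $\nu$ there are linearly independent $F_1,\dots,F_R\in\cR_c$, of total degree at most $5K$ and of degree at most $K$ in $m$, such that
\begin{equation}\label{hyp}
\det(F_i(P_j))\ll X^{-\delta}(Y_t/Y_\nu)^\omega\qquad\text{for all }P_1,\dots,P_R\in\cB_c.
\end{equation}
Then
$$
\#\cS\ll X^{3\delta}(Y_t+X^{1/8}),
$$
where the implied constant depends only on $K$, $\delta$ and the constant in \eqref{hyp}.
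\end{prop}

\begin{proof}
By \eqref{standing}, the points of $\cS$ have $m,n\le q$. So each $n$ occurs at most once, and each $m$ occurs $O(X^\delta)$ times. This gives $\#\cS\ll X^\delta\min(M,N)$, and we may therefore assume that $Y_t\le\min(M,N)$. In particular $t\ll\log X$. Put $D=5K$.

\medskip\noindent\textbf{Step 1: norms.}
Let $\|f\|_c$ be the maximum of $|f|$ on $\cB_c$. We also give the space of real polynomials the Euclidean structure in which $\langle f,g\rangle$ is the mean of $fg$ over $\cB_c$. Map $\cB_c$ affinely onto the unit square. Compactness then shows, uniformly in $c$, that the two norms are equivalent in degree at most $D$, and that in these degrees
\begin{equation}\label{mult}
\|f\|_c\|g\|_c\ll\|fg\|_c.
\end{equation}

The sides of $\cB_c$ have length at least $1$ in the coordinates $x,y$. So a non-zero $f\in\Z[x,y]$ becomes, on the unit square, a polynomial with a coefficient of top degree at least $1$ in absolute value. Hence there is $\kappa=\kappa(D)\in(0,1)$ such that
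\begin{equation}\label{kappa}
\|f\|_c>\kappa\qquad\text{for all non-zero }f\in\Z[x,y]\text{ with }\deg f\le D.
\end{equation}

Let $\Lambda_c$ be the lattice spanned by $F_1,\dots,F_R$. Its Gram determinant is the mean of $\det(F_i(P_j))^2/R!$ over $\cB_c^R$. By \eqref{hyp},
\begin{equation}\label{covol}
\covol(\Lambda_c)\ll X^{-\delta}(Y_t/Y_\nu)^\omega.
\end{equation}

\medskip\noindent\textbf{Step 2: thin cells.}
Call $c$ \emph{thin} if there is an irreducible $f\in\cR_c$ of degree at most $D$ with $\|f\|_c\le\kappa$. Such an $f$ vanishes on all of $\cS_c$, because its values there are integers. By \eqref{kappa} and Lemma \ref{gauss}(iii), it has a monomial divisible by $mn^2$.

Every cell of level $t$ is thin. Indeed, \eqref{covol} and Minkowski's theorem give a non-zero $F\in\Lambda_c$ with $\|F\|_c\ll X^{-\delta/R}$. By Lemma \ref{gauss}, $F$ is a non-zero integer times a product of at most $D$ primitive irreducible polynomials. For large $X$, \eqref{mult} forces one of them to have norm at most $\kappa$.

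If the cell of level $0$ is thin, Lemma \ref{curves}(ii) gives $\#\cS\ll X^{1/8+\delta}$ and we are done. Otherwise every point of $\cS$ belongs to a thin cell $c$, of some level $\nu\ge1$, whose parent $c'$ is not thin. We shall show that such a cell satisfies
\begin{equation}\label{claim}
\#\cS_c\ll Z:=X^\delta Y_t/Y_{\nu-1}.
\end{equation}
This suffices, since it gives
$$
\#\cS\ll\sum_{\nu=1}^tY_\nu\cdot X^\delta Y_t/Y_{\nu-1}\le tX^{2\delta}Y_t.
$$

Let $f$ be a polynomial showing that $c$ is thin. By Lemma \ref{curves}(iii) we may assume that its degree in $m$ is at least $2$. Rescale $f$ so that it is primitive in $\cR_{c'}$. As $c'$ is not thin,
\begin{equation}\label{large}
\|f\|_{c'}>\kappa.
\end{equation}

\medskip\noindent\textbf{Step 3: an auxiliary prime.}
By Lemma \ref{curves}(i) we may assume that $f$ is proportional to some $f^*\in\Z[m,n]$ with coefficients of size at most $X^{O(1)}$. Discard the points of $\cS_c$ at which $\partial f^*/\partial m$ vanishes; there are at most $D^2$ of them. At any other point $P$, the integer $q\frac{\partial f^*}{\partial m}(P)$ has $O(1)$ prime factors greater than $X^\delta$. So for a suitable constant $C$, one of the $C$ smallest primes above $Z$ does not divide it. These primes are $O(Z)$ by Bertrand's postulate.

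Fix one of them, say $\ell$, with $\ell\nmid q$. There are at most $D\ell$ points of $\F_\ell^2$ at which $f^*$ vanishes and $\partial f^*/\partial m$ does not. To prove \eqref{claim}, it is enough to show that at most $D^2$ points of $\cS_c$ reduce to any one of them. Suppose instead that a set $\mathcal P\subset\cS_c$ of more than $D^2$ points does so.

\medskip\noindent\textbf{Step 4: filtering by powers of $f$.}
We work with the ring and the norms of the parent $c'$. Let $\Lambda_j$ consist of the elements of $\Lambda_{c'}$ that are divisible by $f^j$ in $\Q[m,n]$. Then $\Lambda_j=0$ for $j>K/2$, and $\Lambda_j/\Lambda_{j+1}$ is free, of rank $R_j$ say. We have $\sum_jR_j=R$, so Cauchy's inequality and \eqref{omega} give
\begin{equation}\label{ranks}
\sum_j\frac{R_j(R_j-1)}2\ge\frac{R^2}{K+2}-\frac R2\ge\omega.
\end{equation}

Fix $j$ with $R_j\ge1$, and let $f^jG_1,\dots,f^jG_{R_j}$ represent a basis of $\Lambda_j/\Lambda_{j+1}$. By Lemma \ref{gauss}(ii), the $G_i$ lie in $\cR_{c'}\subset\Z[1/q][m,n]$. No non-trivial rational combination of them is divisible by $f$, so by B\'ezout's theorem none vanishes on all of $\mathcal P$. We can therefore choose $P_1,\dots,P_{R_j}\in\mathcal P$ with
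$$
\Delta_j:=\det(G_i(P_k))\ne0.
$$
This is an integer, and Lemma \ref{local} shows that $|\Delta_j|\ge\ell^{R_j(R_j-1)/2}$.

For an upper bound, let $P\in\mathcal P$ and consider the linear form $F\mapsto(F/f^j)(P)$ on $\Lambda_j\otimes\R$. It vanishes on $\Lambda_{j+1}\otimes\R$, and by \eqref{mult} and \eqref{large},
$$
|(F/f^j)(P)|\le\|F/f^j\|_{c'}\ll\|F\|_{c'}.
$$
It thus induces a form of norm $O(1)$ on the Euclidean quotient of these two spaces. Hadamard's inequality gives $|\Delta_j|\ll\covol(\Lambda_j/\Lambda_{j+1})$.

The product of these covolumes is $\covol(\Lambda_{c'})$. From \eqref{ranks} and \eqref{covol} we conclude that
$$
\ell^\omega\le\prod_j|\Delta_j|\ll X^{-\delta}(Y_t/Y_{\nu-1})^\omega.
$$
For large $X$ this contradicts $\ell>Z$. So \eqref{claim} holds, and the proposition follows.
\end{proof}

\subsection{Small classes and proof of Theorem \ref{count1}}

Relation \eqref{bd} can be written as
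$$
3(2b+d-2)^2+(d-2)^2=16.
$$
Since $2\le d\le4$, it gives $2b+d-2\ge2$. By Cauchy's inequality it also gives $\frac32(2b+d-2)+\frac12(d-2)\le4$. Therefore
\begin{equation}\label{bdineq}
b+d/2\ge2,\qquad 4\le3b+2d\le8,\qquad b+d\le4.
\end{equation}
In particular $Y\ge X^{1/8}$.

Take $\delta=\epsilon/10$ and the chain $r_\nu=1$, $L_\nu=2^\nu$, stopped so that
$$
X^{2\delta}Y\le Y_t<2X^{2\delta}Y.
$$
The ring of every cell is then $\Z[m,n,h]$. Let $K$ be a large integer, depending only on $\epsilon$, and put
$$
\rho_k=\lfloor bK+dk\rfloor,\qquad e(j)=\max(0,\lceil-j/2\rceil).
$$
We use the polynomials
$$
F_{k,j}=m^{e(j)}n^{2e(j)+j}h^{k-e(j)}\qquad(0\le k\le K,\ -2k\le j\le\rho_k-2k).
$$
All the exponents are non-negative, so $F_{k,j}\in\Z[m,n,h]$. The term of $F_{k,j}$ of highest degree in $m$ is a non-zero multiple of $m^kn^{2k+j}$. Hence these polynomials are linearly independent. Their total degree is at most $5K$ by \eqref{bdineq}, and their number is
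$$
R=\sum_{k=0}^K(\rho_k+1)=(b+d/2)K^2+O(K).
$$

Consider a cell of level $\nu$ whose interval begins at $n_1$. Write
$$
n=n_1+Nz/Y_\nu,\qquad U=mn^2/X,\qquad \tau=a/X,
$$
so that $0\le z\le1$ and $0\le U\le4$ on $\cB_c$. Then
\begin{equation}\label{normalise}
F_{k,j}=N^jH^kq^{e(j)}\,(n/N)^{-2K}\,\Phi_{k,j},\qquad
\Phi_{k,j}:=(n/N)^{j+2K}U^{e(j)}(U-\tau)^{k-e(j)}.
\end{equation}
We claim that for all $P_1,\dots,P_R\in\cB_c$,
\begin{equation}\label{taylor}
\det(\Phi_{k,j}(P_i))\ll Y_\nu^{-\omega},\qquad\text{where }\omega:=\sum_{k=0}^K\frac{\rho_k(\rho_k+1)}2.
\end{equation}

In proving this we may assume that $|\tau|\le Y_\nu^{-d}$. If $|a|\le X^{1-\epsilon}Y^{-d}$, this holds because $Y_t^d\le16X^{8\delta}Y^d$. If $d=2$, then $\rho_k-2k$ does not depend on $k$, so for fixed $j$ the index $k$ takes every value from $e(j)$ to $K$. Unitriangular row operations then replace $\tau$ by $0$.

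Now $\Phi_{k,j}$ is a polynomial in $z$ and $U$, of degree at most $K$ in $U$, whose coefficient of $z^lU^{k'}$ is
$$
O\big(Y_\nu^{-l-d(k-k')}\big).
$$
By the Cauchy--Binet formula, the determinant in \eqref{taylor} is a sum of $O(1)$ terms, one for each set $\mathcal A$ of $R$ distinct pairs $(l,k')$ with $l\ge0$ and $0\le k'\le K$. The term attached to $\mathcal A$ is $O(Y_\nu^{-w(\mathcal A)})$, where
$$
w(\mathcal A)=\sum_{(l,k')\in\mathcal A}(l-dk')+d\sum_{k=0}^Kk(\rho_k+1).
$$
Exactly $R$ pairs satisfy $l-dk'\le bK$, namely those with $l\le\rho_{k'}$. So $w(\mathcal A)$ is least for this set of pairs, and its value there is $\omega$. This proves \eqref{taylor}.

It remains to collect the factors in \eqref{normalise}. By \eqref{bd},
$$
\omega=\frac{3b^2+3bd+d^2}6K^3+O(K^2)=\frac{3b+2d}3K^3+O(K^2).
$$
Summing over all $R$ pairs $(k,j)$, we find that
\begin{align*}
\sum k&=\Big(\frac b2+\frac d3\Big)K^3+O(K^2)=\frac\omega2+O(K^2),\\
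\sum j&=\omega-2\sum k=O(K^2),\\
\sum e(j)&=\sum_{k=0}^Kk(k+1)=\frac{\omega}{3b+2d}+O(K^2),
\end{align*}
with absolute implied constants. Since $1\le N,H,q\le X$, it follows that
$$
\det(F_{k,j}(P_i))\ll X^{O(K^2)}(Y/Y_\nu)^\omega\le X^{O(K^2)-2\delta\omega}(Y_t/Y_\nu)^\omega.
$$
For large $K$ this gives \eqref{hyp}. Condition \eqref{omega} also holds for large $K$, because \eqref{bdineq} shows that
$$
\omega\le\tfrac83K^3+O(K^2),\qquad \frac{R^2}{K+2}-\frac R2\ge4K^3+O(K^2).
$$
Proposition \ref{main} now yields $\#\cS\ll X^{5\delta}Y$, which proves Theorem \ref{count1}.\qed

\subsection{Factorable moduli and proof of Theorem \ref{count2}}

Put $\delta=\epsilon/10$ and $Y=X^{1/2}q^{-3/8}$. Then $Y\ge X^{1/8}$, and $Y\ge q^{1/4}$ because $q\le X^{4/5}$.

We build a chain in two stages. First keep $L_\nu=1$, and multiply $r_\nu$ by the exact prime power factors of $q_1$, one at a time, until it first reaches $q^{1/4}$. At that moment $r_\nu\le X^\delta Y$. Then keep $r_\nu$ fixed and double $L_\nu$ until $X^{2\delta}Y\le Y_t<2X^{2\delta}Y$. At every level,
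\begin{equation}\label{rlow}
r_\nu\ge r_tY_\nu/Y_t\ge q^{1/4}Y_\nu/Y_t.
\end{equation}

Consider a cell $c$ of level $\nu$, and write $r=r_\nu$ and $q'=q/r$. Choose integers $u,v$ with $ur^2+vq'=1$ and put $h'=uh+vx^2y\in\cR_c$. Then $q'h'$ is $x^2y$ plus a combination of monomials properly dividing $x^2y$. For a large integer $K$, depending only on $\epsilon$, we use the $R=(K+1)(2K+1)$ polynomials
$$
F_{k,l}=y^{k-e}x^{l-2e}(h')^{e},\qquad e=\min(k,\lfloor l/2\rfloor),\qquad 0\le k\le K,\quad 0\le l\le2K.
$$
The polynomial $(q')^eF_{k,l}$ is $y^kx^l$ plus a combination of its proper divisors. So the $F_{k,l}$ are linearly independent, they satisfy the degree conditions of Proposition \ref{main}, and
$$
\det(F_{k,l}(P_i))=(r/q)^{\sum e}\det\big((y^kx^l)(P_i)\big).
$$
The last determinant does not change when $x$ and $y$ are translated. For points of $\cB_c$ it is therefore $O((M/r)^{\sum k}(N/Y_\nu)^{\sum l})$. Summing over the pairs $(k,l)$,
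$$
\sum k=K^3+O(K^2),\qquad\sum l=2K^3+O(K^2),\qquad\sum e=\tfrac23K^3+O(K^2).
$$
Using $MN^2=X$, then \eqref{rlow} and $Xq^{-3/4}=Y^2$, we obtain
\begin{align*}
\det(F_{k,l}(P_i))&\ll X^{O(K^2)}\big(Xq^{-2/3}r^{-1/3}Y_\nu^{-2}\big)^{K^3}\\
&\le X^{O(K^2)}(Y/Y_t)^{2K^3}(Y_t/Y_\nu)^{7K^3/3}.
\end{align*}
Since $Y/Y_t\le X^{-2\delta}$, both \eqref{hyp} and \eqref{omega} hold with $\omega=7K^3/3$ once $K$ is large. Proposition \ref{main} gives $\#\cS\ll X^{5\delta}Y$, which proves Theorem \ref{count2}.\qed

\section{Proof of Theorems \ref{small}, \ref{smooth} and \ref{range}}\label{final}

We may assume that $\epsilon<1$. For $q<X^{1/2}$ all three theorems follow from \eqref{hooley}, so let $q\ge X^{1/2}$ and $H=X/q$.

\subsection{Reduction to large square factors}

We begin as in \cite{Nunes1,Nunes2}. The identity $\mu^2(k)=\sum_{mn^2=k}\mu(n)$ gives
$$
E(X,q,a)=\sum_{\substack{n\le X^{1/2}\\(n,q)=1}}\mu(n)\Bigg(\sum_{\substack{m\le X/n^2\\ mn^2\equiv a\ (\mathrm{mod}\ q)}}1-\frac1{\varphi(q)}\sum_{\substack{m\le X/n^2\\(m,q)=1}}1\Bigg).
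$$
Each of the two terms in the bracket is $X/(qn^2)+O(1)$, so the $n\le H^{1/2}$ contribute $O(H^{1/2})$. For larger $n$ we bound the two terms separately. The second contributes $O(XH^{-1/2}/\varphi(q))$, and we split the first into dyadic ranges of $n$. Thus, for every $\eta>0$,
\begin{equation}\label{reduction}
E(X,q,a)\ll_\eta X^\eta\Big(H^{1/2}+\max_{H^{1/2}\le N\le X^{1/2}}\#\cS(N)\Big).
\end{equation}

\subsection{Conclusion}

If $q\le X^{4/5-\epsilon}$, then $H^{1/2}\le X^{1/2}q^{-3/8}\le HX^{-5\epsilon/8}$. Theorem \ref{smooth} therefore follows from \eqref{reduction} and Theorem \ref{count2}, both used with $\epsilon/8$ as the small parameter. One can take $\delta=\epsilon/80$.

We turn to Theorem \ref{range}. Write $q=X^\lambda$, so that $\lambda\le\theta-\epsilon$, and put
$$
\vartheta=\max(\theta_0,\lambda+\epsilon/4),\qquad s=\sqrt{3\vartheta(4-5\vartheta)},\qquad
b=\frac{2s}{3(1-\vartheta)},\qquad d=\frac{\vartheta-s}{1-\vartheta}.
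$$
As $\vartheta$ increases from $\theta_0$ to $4/5$, the number $s$ decreases and $d$ increases from $2$ to $4$. Direct substitution verifies \eqref{bd} and gives
$$
3b+2d=\frac{2\vartheta}{1-\vartheta},\qquad d(1-\vartheta)=1-\alpha(\vartheta).
$$
The number $Y$ of Theorem \ref{count1} is then $X^\sigma$, with
\begin{equation}\label{sigma}
\sigma=\frac{1-\lambda}2+\frac{\lambda(1-\vartheta)}{2\vartheta}=1-\lambda-\frac{\vartheta-\lambda}{2\vartheta}\le1-\lambda-\frac\epsilon8.
\end{equation}

We check the hypothesis of that theorem. If $\vartheta=\theta_0$, which is always so when $\theta=\theta_0$, then $d=2$ and nothing is required of $a$. Otherwise $\vartheta=\lambda+\epsilon/4\le\theta-3\epsilon/4$. In this case $\alpha(\vartheta)\ge\alpha(\theta)+3\epsilon/4$, and
$$
\sigma=1-\vartheta+\frac\epsilon4\Big(1-\frac1{2\vartheta}\Big)\le1-\vartheta+\frac{3\epsilon}{32}.
$$
It follows that
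$$
|a|Y^d\le X^{\alpha(\theta)+1-\alpha(\vartheta)+3\epsilon/8}\le X^{1-3\epsilon/8}.
$$

In both cases Theorem \ref{count1} applies with $\epsilon/32$ in place of $\epsilon$. Taking $\eta=\epsilon/32$ in \eqref{reduction} and using \eqref{sigma}, we get
$$
E(X,q,a)\ll X^{\epsilon/16}Y\le\frac{X^{1-\epsilon/16}}q.
$$
This proves Theorem \ref{range}. Since $\alpha(4/5)=1/5$, it also proves Theorem \ref{small}.\qed

\end{document}
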